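# Local limit theorems for solvable Baumslag–Solitar groups and lattices of Sol

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact asymptotics of symmetric, finitely supported random walks on the groups $BS(1,q)$, on the lattices of Sol and, more generally, on extensions of an abelian group by a hyperbolic automorphism. The return probability is equivalent to $Cn^{1/6}\exp(-\kappa n^{1/3})$, where $\kappa$ depends only on a variance and an entropy. We also find the constant in the exponent for every group $\mathbb Z^d\rtimes\mathbb Z^m$ of exponential growth. The main tool is a squeeze between two truncations of an infinite system of equations whose levels converge exponentially fast to a limiting equation. Similar systems appear in the analysis of closed lambda terms by Bendkowski, Bodini and Dovgal.

## 1. Introduction

Let $\mu$ be a symmetric probability measure whose finite support generates a group $G$, and let $p_n=\mu^{*n}(e)$ be the return probability of the associated random walk. For uniform $\mu$, it counts the words of length $n$ representing the identity. A *local limit theorem* is an asymptotic equivalent of $\mu^{*n}(g)$. Such theorems are known for groups of polynomial growth [3] and for hyperbolic groups [10]; see [20] for background.

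Much less is known for solvable groups of exponential growth. Work of Varopoulos [19], Alexopoulos [2], and Pittet and Saloff-Coste [15] gives
$$\exp(-c_1n^{1/3})\le p_{2n}\le \exp(-c_2n^{1/3})$$
for polycyclic groups of exponential growth and for $BS(1,q)=\langle a,t\mid tat^{-1}=a^q\rangle$, $|q|\ge2$. Revelle [16], and then Bartholdi and Woess [6], obtained equivalents for special walks on lamplighter groups, where an explicit computation is possible. For wreath products, the constant in the exponent can be derived from the Donsker–Varadhan theorem [8, 17]. On the enumerative side, several families of groups have a D-finite cogrowth series [1], but $BS(1,q)$ does not [9]. To our knowledge, no equivalent of $p_{2n}$ was known on $BS(1,2)$ or on any polycyclic group of exponential growth, and even the convergence of $n^{-1/3}\log p_{2n}$ was open there.

In this paper we settle the problem for all groups $N\rtimes\mathbb Z$ in which $N$ is abelian and the automorphism is hyperbolic. For every $\mu$ and $g$, subject to the obvious parity condition,
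$$\mu^{*n}(g)\sim C\,n^{1/6}\exp(-\kappa n^{1/3}),\qquad \kappa=\tfrac32(\pi\sigma h)^{2/3}.$$
Here $\sigma^2$ is the variance of the projection of $\mu$ to $\mathbb Z$, and $h$ is the entropy of the automorphism. Table 1 lists some cases. For all groups $\mathbb Z^d\rtimes\mathbb Z^m$ of exponential growth, hyperbolic or not, we compute the limit of $n^{-1/3}\log p_{2n}$.

**Table 1.** Simple random walks. The constant $\kappa$ is rounded to three decimals.

| Group | Generators | $\sigma^2$ | $e^h$ | $\kappa$ |
|---|---|---|---|---|
| $BS(1,2)$ | $a^{\pm1},t^{\pm1}$ | $1/2$ | $2$ | 2.000 |
| $BS(1,3)$ | $a^{\pm1},t^{\pm1}$ | $1/2$ | $3$ | 2.719 |
| $\mathbb Z^2\rtimes\mathbb Z$, matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ | $\pm e_1,\pm e_2,t^{\pm1}$ | $1/3$ | $(3+\sqrt5)/2$ | 2.175 |
| $(\mathbb Z/2)\wr\mathbb Z$ | $a,t^{\pm1}$ | $2/3$ | $2$ | 2.201 |

Our approach shares a viewpoint with that of Bendkowski, Bodini and Dovgal [7, Section 5]. They study infinite systems of equations whose levels approach a limiting system exponentially fast, and squeeze the solution between those of truncated systems. Such systems also arise here. On $BS(1,q)$, after a Fourier transform, the first-passage generating functions of the simple random walk satisfy
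$$F_j=\tfrac z4+\tfrac z2\cos(2\pi q^{-j}\theta)\,F_j+\tfrac z4F_jF_{j+1},$$
with limiting equation $F=\frac z4(1+F)^2$. The theorem of [7] does not apply directly, because the coefficients change sign and the result must be integrated over $\theta$. We work with the underlying linear system, and use domination of quadratic forms.

Several other ingredients are classical. The reduction to ergodic operators appears in [12, 13]. That rare, long, nearly free stretches govern a spectral edge is Lifshitz's principle, and comparing Dirichlet and Neumann truncations is a standard way to prove it [11, 18]. For chains with independent potentials, the amplitude of the Lifshitz tail was studied by Nieuwenhuizen and Luck [14].

Section 2 introduces the groups and the analytic tools, and Section 3 collects basic estimates. Section 4 develops the squeeze for infinite systems. The local limit theorem is proved in Section 5, and higher rank is treated in Section 6. Section 7 lists open questions.

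## 2. Preliminaries

### 2.1. Groups and walks

Let $N\ne0$ be a countable abelian group with an action $\alpha$ of $\mathbb Z^m$. Let $G=N\rtimes\mathbb Z^m$, with product $(a,k)(b,l)=(a+\alpha^kb,k+l)$. Throughout, $\mu$ is a symmetric probability measure whose support is finite and generates $G$.

We write the elements of the support as $s=(a_s,k_s)$. Let $\nu$ be the law of $k_s$ and put $r=\max|k_s|$, where $|\cdot|$ is the maximum norm. The *period* $\mathsf d$ is $2$ if all words in the support that represent $e$ have even length, and $1$ otherwise. For $m=1$ we put $\sigma^2=\sum_k k^2\nu(k)$.

Let $X$ be the compact dual group of $N$, written additively, with Haar probability measure $\operatorname{vol}=dx$. The dual action $(T^jx)(a)=x(\alpha^ja)$ preserves this measure.

**Definition 2.1.** Let $m=1$. We call $\alpha$ *hyperbolic* if there are second countable, locally compact abelian groups $V_+,V_-$, with automorphisms also denoted by $T$, such that:

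1. there is a continuous surjective homomorphism $\Pi:V_+\times V_-\to X$ which commutes with $T$ and has discrete kernel $\Lambda$;
2. as $j\to+\infty$, we have $T^{-j}\to0$ on $V_+$ and $T^j\to0$ on $V_-$, uniformly on compact sets.

Then $\Pi$ is a local isomorphism. We normalise Haar measures $du$ on $V_+$ and $dv$ on $V_-$ so that $du\,dv$ corresponds to $dx$. The *entropy* $h$ is defined by the condition that $T$ multiplies $du$ by $e^h$. Since $T$ preserves $dx$, it multiplies $dv$ by $e^{-h}$. One of the groups $V_\pm$ is non-trivial, so condition 2 forces $h>0$.

**Example 2.2.** The following automorphisms are hyperbolic.

- A matrix in $GL_d(\mathbb Z)$ without eigenvalues of modulus one. Here $V_\pm$ are the unstable and stable subspaces of its transpose, and $e^h$ is the product of the moduli of the expanding eigenvalues. The case $d=2$ includes every lattice of Sol.
- Multiplication by $q$ on $\mathbb Z[1/q]$, which gives $BS(1,q)$. Here $V_+=\mathbb R$, $V_-=\prod_{p\mid q}\mathbb Q_p$ and $e^h=|q|$.
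- The shift on $\bigoplus_{\mathbb Z}A$, with $A\neq0$ finite abelian, which gives $A\wr\mathbb Z$. Here $V_\pm$ consist of the sequences in $\hat A^{\mathbb Z}$ vanishing far to the left or far to the right, and $e^h=|A|$.

### 2.2. Analytic tools

For $x\in X$ and $j\in\mathbb Z^m$, put $\omega_s(j)=(T^jx)(a_s)$ and
$$(P_xf)(j)=\sum_s\mu(s)\,\omega_s(j)f(j+k_s),\qquad H_x=1-P_x .$$
Since $\mu$ is symmetric, $P_x$ is a self-adjoint contraction of $\ell^2(\mathbb Z^m)$. Along a word with product $(a,k)$, started at the site $j$, the phases multiply to $(T^jx)(a)$. Orthogonality of characters therefore gives
$$p_n=\int_X P_x^n(0,0)\,dx .$$

For $I\subset\mathbb Z^m$ define
$$Q_{x,I}(f)=\frac12\sum_{j,s:\ j,\,j+k_s\in I}\mu(s)\,\bigl|f(j)-\omega_s(j)f(j+k_s)\bigr|^2. \tag{2.1}$$
We refer to the pairs $(j,s)$ as *edges*. The form of $H_x$ is $Q_x=Q_{x,\mathbb Z^m}$. We truncate it to $I$ in two ways.

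- The *free* truncation $H_{x,I}$ is the operator of the form $Q_{x,I}$.
- The *absorbing* truncation is the restriction of $Q_x$ to functions vanishing outside $I$.

The trivial character $x=0$ gives the *limiting system* $H_0$. For $m=1$, it annihilates affine functions and multiplies $e^{i\xi j}$ by
$$\varepsilon(\xi)=1-\sum_k\nu(k)\cos k\xi=\tfrac12\sigma^2\xi^2+O(\xi^4).$$

The next inequality goes back to Barta [5].

**Lemma 2.3 (Comparison with the limiting system).** Let $\beta$ be a function on $I$ bounded between two positive constants. For $f\in\ell^2(I)$,
$$Q_{x,I}(f)\ \ge\ Q_{0,I}(|f|)\ \ge\ \sum_{j\in I}\frac{(H_{0,I}\beta)(j)}{\beta(j)}\,|f(j)|^2 .$$

*Proof.* The first inequality is the triangle inequality on each edge. The second follows from $2|f(i)f(j)|\le\frac{\beta(j)}{\beta(i)}|f(i)|^2+\frac{\beta(i)}{\beta(j)}|f(j)|^2$. ∎

A bounded measurable family of operators $A=(A_x)$ is *covariant* if $A_{T^lx}(i,j)=A_x(i+l,j+l)$. Put $\tau(A)=\int A_x(0,0)\,dx$. By invariance of $dx$, we have $\tau(AA')=\tau(A'A)$. Define
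$$\phi_n(E)=\max(1-E,0)^n,\qquad Z_n=\tau(\phi_n(H)).$$
For $n\ge2$, the function $\phi_n$ is $C^1$, convex and non-increasing.

**Lemma 2.4.**

1. If $A\ge A'$ are covariant and self-adjoint, then $\tau(\phi_n(A))\le\tau(\phi_n(A'))$.
2. If $f$ is a unit vector supported in $I$, then $\sum_{j\in I}\phi_n(H_x)(j,j)\ge\phi_n(Q_x(f))$.
3. For even $n$, we have $p_n=\mathsf d\,Z_n+O(e^{-cn})$ with some $c>0$.

*Proof.* (1) Put $A_t=A'+t(A-A')$. Then $\frac d{dt}\tau(\phi(A_t))=\tau(\phi'(A_t)(A-A'))$ for polynomials $\phi$, and hence for $C^1$ functions. For $\phi=\phi_n$ this derivative is non-positive.

(2) Since $\phi_n(H_x)\ge0$, the sum is at least $\langle\phi_n(H_x)f,f\rangle$. Now apply Jensen's inequality.

(3) The numbers $p_n$ are the moments of a measure on $[-1,1]$, and $Z_n$ is the contribution of $[0,1]$. If $\mathsf d=2$, the odd moments vanish and the measure is symmetric.

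If $\mathsf d=1$, fix a word of odd length representing $e$. The form of $1+P_x$ is (2.1) with a plus sign inside the modulus. Following the word from $j$, we bound $|2f(j)|$ by the sum of boundedly many such moduli near $j$. Hence $1+P_x\ge c$ for all $x$. ∎

From now on $C,c>0$ and $\vartheta\in(0,1)$ denote constants depending only on $G$, $\mu$ and the fixed neighbourhood $U$ chosen below. They may change from line to line. Any further dependence is shown by a subscript.

## 3. Basic estimates

### 3.1. Pins

Fix a neighbourhood $U$ of $0$ in $X$. A site $j$ is *good* if $T^jx\in U$, and *bad* otherwise. Write $Q^b(f)=Q_{x,\,b+[-R,R]^m}(f)$.

**Lemma 3.1.** There are $R\ge r$ and $C_0$ such that, for all $x$, $f$ and $|j-b|\le r$:

1. $|f(j)-f(b)|^2\le C_0Q^b(f)$;
2. if $b$ is bad or $f(b)=0$, then $|f(j)|^2\le C_0Q^b(f)$.

*Proof.* Write an element $g=(a,k)$ as a word in the support. If $R$ is large enough in terms of $g$, the triangle inequality along this word gives
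$$|f(b)-(T^bx)(a)f(b+k)|^2\le C_gQ^b(f).$$
The elements $g=(0,k)$ with $|k|\le r$ give (1), and hence (2) when $f(b)=0$.

By compactness, there are finitely many $a_i\in N$ such that $\max_i|1-y(a_i)|\ge c$ for all $y\notin U$. If $b$ is bad, the elements $g=(a_i,0)$ give $|f(b)|^2\le CQ^b(f)$. Together with (1), this proves (2). ∎

We call $b$ a *pin* of $f$ if $b$ is bad or $f(b)=0$.

### 3.2. Wells

Until the end of Section 5, $m=1$ and $\alpha$ is hyperbolic. Choose compact symmetric neighbourhoods $W_\pm$ of $0$ in $V_\pm$ with $T^{-1}W_+\subset W_+$ and $TW_-\subset W_-$. They exist: take the union of the contracted images of any compact symmetric neighbourhood. After contracting them further, $W=W_+\times W_-$ satisfies
$$\Lambda\cap(T^iW-W)=\{0\}\qquad(i=-1,0,1). \tag{3.1}$$
We take $U=\Pi(W)$, and put
$$D_+=W_+\setminus T^{-1}W_+,\qquad D_-=W_-\setminus TW_-.$$
Both sets have positive measure, since $h>0$. A *well* is a maximal interval of good sites. The well $[i,i+L]$ has *length* $L$.

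**Lemma 3.2.**

1. All sites of $[0,L]$ are good if and only if $x=\Pi(T^{-L}u,v)$ with $(u,v)\in W$. This interval is a well if and only if $(u,v)\in D_+\times D_-$. In these coordinates, $dx=e^{-hL}\,du\,dv$.
2. For $i\ge L$, the set of $x$ for which all sites of $[0,L]\cup[i,i+L']$ are good has measure at most $Ce^{-h(L+L')}$.
3. For $(u,v)\in W$, $j\ge0$ and $s$ in the support,
$$|1-\Pi(0,T^jv)(a_s)|+|1-\Pi(T^{-j}u,0)(a_s)|\le C\vartheta^j .$$

*Proof.* (1) Each good site $j$ gives a unique lift $\tilde x_j\in W$ of $T^jx$. By (3.1), consecutive good sites satisfy $\tilde x_{j+1}=T\tilde x_j$. This gives the parametrisation. For the same reason, $-1$ is good exactly when $T^{-1}v\in W_-$, and $L+1$ is good exactly when $Tu\in W_+$.

(2) Fix $v$ and put $y=T^{i-L}u$. By (1), the second interval is good only if
$$(y,T^iv)\in\eta+T^{-L'}W_+\times W_-$$
for some $\eta=(\eta_+,\eta_-)\in\Lambda$. Every such $\eta$ has $\eta_-\in T^iv+W_-$. By (3.1), the corresponding sets $\eta_++W_+$ are therefore pairwise disjoint. They lie in $T^{i-L}(W_++W_++W_+)$, so there are at most $Ce^{h(i-L)}$ of them.

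The admissible $y$ thus have measure at most $Ce^{h(i-L)-hL'}$, and the admissible $u$ have measure at most $Ce^{-hL'}$. Now use (1).

(3) Let $\delta_j$ be the maximum of $|\arg\Pi(0,v)(a_s)|$ over $v\in T^jW_-$. It decreases to $0$. Choose $i$ with $T^iW_-+T^iW_-\subset W_-$. Once $\delta_j<\pi/2$, doubling $v$ shows that $\delta_{j+i}\le\delta_j/2$. The argument for $V_+$ is the same. ∎

In particular, almost every $x$ has no infinite well. Part (3) is the exponential convergence condition: inside a well, the system differs from $H_0$ by an amount exponentially small in the distance to the ends.

### 3.3. A uniform lower bound

Let $I\subset\mathbb Z$ be an interval, possibly infinite, and let $f\in\ell^2(I)$. Let $\mathcal P$ be a non-empty set of pins $b$ of $f$ with $[b-R,b+R]\subset I$. Assume that $\mathcal P$ is unbounded in each direction in which $I$ is unbounded. Define $\gamma$ on $I$ as follows.

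- On $\mathcal P$, put $\gamma=0$.
- Between consecutive points $b<b'$ of $\mathcal P$, put $\gamma=b'-b$.
- Between an end $j_1$ of $I$ and the nearest point $b$ of $\mathcal P$, put $\gamma=2(|j_1-b|+r)$.

**Proposition 3.3.** There is a constant $L_0$ such that, in this situation,
$$Q_{x,I}(f)\ \ge\ \frac9{10}\cdot\frac{\pi^2\sigma^2}2\sum_{j\in I}\frac{|f(j)|^2}{\max(\gamma(j),L_0)^2}.$$

*Proof.* Put $\delta=1/40$. Each edge occurs in at most $2R+1$ of the forms $Q^b$. Lemmas 2.3 and 3.1 therefore give
$$Q_{x,I}(f)\ge(1-\delta)\,Q_{0,I}(|f|)+c\sum_{\operatorname{dist}(j,\mathcal P)\le r}|f(j)|^2. \tag{3.2}$$

At each finite end $j_1$ of $I$, add a fictitious point at distance $2(|j_1-b|+r)$ beyond the nearest $b\in\mathcal P$. On a segment between consecutive points, of length $\gamma$ and with midpoint $j_0$, set
$$\beta(j)=\frac{\cos\xi(j-j_0)}{\cos(\xi\gamma/2)},\qquad \xi=\frac{(1-\delta)\pi}{\max(\gamma,L_0)} .$$
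Then $\beta=1$ on $\mathcal P$ and $1\le\beta\le C$. Moreover, $\beta$ is Lipschitz with constant $C/L_0$. We apply Lemma 2.3 with this $\beta$.

If $\operatorname{dist}(j,\mathcal P)\le r$, then $|H_{0,I}\beta(j)|\le C/L_0$. For large $L_0$, the last sum in (3.2) absorbs this error and supplies the required weight at $j$.

If $\operatorname{dist}(j,\mathcal P)>r$, then $H_0\beta(j)=\varepsilon(\xi)\beta(j)$. Near an end of $I$, the function $\beta$ increases outwards up to distance $r$ beyond that end. The terms of $H_0\beta(j)$ omitted from $H_{0,I}\beta(j)$ are thus non-positive. Hence
$$\frac{H_{0,I}\beta(j)}{\beta(j)}\ge\varepsilon(\xi)\ge(1-\delta)\frac{\sigma^2\xi^2}2$$
for large $L_0$. Since $(1-\delta)^4\ge9/10$, the claim follows. ∎

## 4. Infinite systems

We now find the lowest eigenvalue attached to a well of length $L$ with error $o(L^{-3})$. This is the precision that an asymptotic equivalent requires. We truncate the system at distance $K\ge2R+2$ outside the well, and later let $K\to\infty$. The constants $C$ and $\vartheta$ do not depend on $K$.

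### 4.1. Systems with one wall

**Proposition 4.1.** Let $v\in D_-$, $x=\Pi(0,v)$ and $H^-=H_{x,[-K,\infty)}$. There are a solution $\Psi_-$ of $H^-\Psi_-=0$ and a real number $\ell_-^K(v)$ such that:

1. $|\Psi_-(j)-j-\ell_-^K(v)|\le C\vartheta^j$ for $j\ge0$;
2. $|\Psi_-(j)|^2\le C(1+|j|)$ on $[-K,r]$, and $Q_{x,[-K,r]}(\Psi_-)\le C$;
3. $|\ell_-^K(v)|\le C$, and $\ell_-^K(v)$ is continuous in $v$ and non-increasing in $K$.

*Proof.* Write $Q=Q_{x,[-K,\infty)}$. We construct the solution, compare it with the limiting system, and then identify the constant.

*First part.* The site $-1$ is bad. By Lemma 3.1, both $|f(-1)|^2$ and $\sum_{j\ge-K+R}|f(j+1)-f(j)|^2$ are at most $CQ(f)$. Each of the first $R$ sites is joined to $[-K+R,\infty)$ by at most $R$ edges of length $r$. The Cauchy–Schwarz inequality now gives
$$|f(j)|^2\le C(1+|j|)\,Q(f)\qquad(j\ge-K). \tag{4.1}$$
Consequently, the functions with $Q(f)<\infty$ form a Hilbert space with norm $Q^{1/2}$.

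Put $\psi(j)=\max(j,0)$ and $\zeta=H^-\psi$. The function $\zeta$ vanishes for $j\le-r$ and does not depend on $K$. By Lemma 3.2(3), $\zeta(j)=O(\vartheta^j)$.

By (4.1) and the Riesz representation theorem, there is a function $w$ with $Q(w,f)=-\sum_j\zeta(j)\overline{f(j)}$ for all $f$ in this space. It satisfies
$$Q(w)=\sup_{f\neq0}\frac{\bigl|\sum_j\zeta(j)\overline{f(j)}\bigr|^2}{Q(f)}\le C. \tag{4.2}$$
Testing against point masses gives $H^-w=-\zeta$. Hence $\Psi_-=\psi+w$ solves the system, and (2) follows from (4.1) and (4.2).

*Second part.* By (4.1) and Lemma 3.2(3), $H_0w(j)=O(\vartheta^j)$ for $j\ge r$. Consider the Laurent polynomial
$$B(z)=\frac{1-\sum_k\nu(k)z^k}{2-z-z^{-1}} .$$
It is positive on the unit circle, because the support of $\nu$ generates $\mathbb Z$ and $B(1)=\sigma^2/2$. So $1/B$ has exponentially decaying Laurent coefficients.

Let $y(j)=2w(j)-w(j-1)-w(j+1)$ for $j\ge0$, and let $y(j)=0$ for $j<0$. Then $y\in\ell^2(\mathbb Z)$. Its convolution with the coefficients of $B$ equals $H_0w$ for $j\ge r$, is bounded for $|j|<r$, and vanishes for $j\le-r$. Inverting the convolution gives $y(j)=O(\vartheta^j)$.

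The increments of $w$ therefore converge exponentially fast. Their limit is $0$, since they are square summable. Thus $w(j)=\ell+O(\vartheta^j)$ for some complex number $\ell$ with $|\ell|\le C$. This proves (1) with $\ell_-^K(v)=\ell$.

*Third part.* Suppose that $f(j)=j+A+O(\vartheta^j)$ and $f'(j)=j+A'+O(\vartheta^j)$. The matrix $H^-$ is Hermitian. In the following sum, only the pairs of sites on opposite sides of $J$ therefore survive:
$$\lim_{J\to\infty}\sum_{j\le J}\Bigl(H^-f\cdot\overline{f'}-f\cdot\overline{H^-f'}\Bigr)(j)=\sum_{k>0}k^2\nu(k)\,(A-\overline{A'})=\frac{\sigma^2}2(A-\overline{A'}).$$
Taking $f=f'=\Psi_-$ shows that $\ell$ is real. Taking $f=\psi$ and $f'=\Psi_-$ gives
$$\frac{\sigma^2}2\,\ell=Q(w)-\sum_j\zeta(j)\psi(j).$$

Increasing $K$ adds non-negative terms to $Q$, so the supremum in (4.2) cannot increase. Finally, by (4.1) and Lemma 3.2(3), a small change of $v$ changes the norm $Q^{1/2}$ by a factor close to one, and changes $\zeta$ little in the dual norm. This proves (3). ∎

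The reflection $j\mapsto-j$ exchanges $V_+$ and $V_-$. For $u\in D_+$ and $x=\Pi(u,0)$, we therefore obtain a solution $\Psi_+$ on $(-\infty,K]$ with
$$\Psi_+(j)=-j+\ell_+^K(u)+O(\vartheta^{|j|})\qquad(j\le0),$$
which has the analogous properties.

**Definition 4.2.** Put $\ell_\pm=\lim_{K\to\infty}\ell_\pm^K$ and
$$c_+=\int_{D_+}e^{h\ell_+(u)}\,du,\qquad c_-=\int_{D_-}e^{h\ell_-(v)}\,dv .$$

The functions $\ell_\pm$ are bounded, so $0<c_\pm<\infty$.

### 4.2. Squeezing between truncated systems

**Theorem 4.3.** Let $x=\Pi(T^{-L}u,v)$ with $(u,v)\in D_+\times D_-$, and let $I=[-K,L+K]$. Let $E_1\le E_2$ be the two lowest eigenvalues of the free truncation to $I$. Let $\overline E$ be the lowest eigenvalue of the absorbing truncation. Put
$$\mathcal L=L+\ell_-^K(v)+\ell_+^K(u),\qquad \mathcal E=\frac{\pi^2\sigma^2}{2\mathcal L^2}.$$
For $L$ large in terms of $K$, uniformly in $u$ and $v$,
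$$E_1=\mathcal E+O_K(L^{-7/2}),\qquad E_2\ge2\mathcal E,\qquad \overline E\le\mathcal E+\frac{C}{L^3\sqrt{\log K}}+O_K(L^{-7/2}).$$

*Proof.* We bound $E_2$, then construct an approximate eigenfunction, and finally cut it off.

*First part.* If $f$ vanishes at $\lfloor L/2\rfloor$, then $-1$, $\lfloor L/2\rfloor$ and $L+1$ are pins of $f$. For large $L$, we have $\gamma\le L/2+2$ on $I$. Proposition 3.3 then gives $Q_{x,I}(f)\ge2\mathcal E\|f\|^2$. These functions form a subspace of codimension one, so $E_2\ge2\mathcal E$.

*Second part.* Put $\xi=\pi/\mathcal L$ and
$$f_0(j)=\frac{\sin\xi(j+\ell_-^K)}\xi=\frac{\sin\xi(L-j+\ell_+^K)}\xi .$$
Then $H_0f_0=\varepsilon(\xi)f_0$. On $I$, define $f=f_0+e_-+e_+$, where
$$e_-(j)=\Psi_-(j)-(j+\ell_-^K),\qquad e_+(j)=\Psi_+(j-L)-(L-j+\ell_+^K).$$
The correction $e_-$ decays exponentially away from $0$, and $e_+$ decays exponentially away from $L$. In particular, $\|f\|^2\sim L^3/(2\pi^2)$.

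Let $j\le L/2$. The phase $\omega_s(j)$ is the product of $\Pi(0,T^jv)(a_s)$ and $\Pi(T^{j-L}u,0)(a_s)$. The second factor is $1+O(\vartheta^{L/2})$, and $e_+(j)=O(\vartheta^{L/2})$. Up to errors $O_K(L\vartheta^{L/2})$, we may therefore replace $H_{x,I}$ by $H^-$ and $f$ by
$$f_0+e_-=\Psi_-+f_1,\qquad\text{where}\quad f_1(j)=f_0(j)-(j+\ell_-^K)=O\bigl(\xi^2(1+|j|)^3\bigr).$$
We have $H^-\Psi_-=0$ and $H_0f_1=\varepsilon(\xi)f_0$. Hence
$$\bigl(H^--\varepsilon(\xi)\bigr)(f_0+e_-)=(H^--H_0)f_1-\varepsilon(\xi)e_- .$$
The rows of $H^--H_0$ are bounded for $j<0$, and are $O(\vartheta^j)$ for $j\ge0$. So the right-hand side has $\ell^2$ norm $O_K(L^{-2})$.

The half $j>L/2$ is symmetric. Since $\varepsilon(\xi)=\mathcal E+O(L^{-4})$, we obtain
$$\|(H_{x,I}-\mathcal E)f\|=O_K(L^{-7/2})\,\|f\|. \tag{4.3}$$
Some eigenvalue therefore lies within $O_K(L^{-7/2})$ of $\mathcal E$. By the first part, it is $E_1$.

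*Third part.* Let $\delta(j)=\operatorname{dist}(j,[0,L])$, and put
$$\varrho(j)=\max\Bigl(0,\ 1-\frac{\log(1+\delta(j))}{\log(K/2)}\Bigr).$$
The function $\varrho f$ vanishes on every edge leaving $I$, so $Q_x(\varrho f)=Q_{x,I}(\varrho f)$. On an edge from $j$ to $j'$ with phase $\omega$,
$$|\varrho(j)f(j)-\omega\varrho(j')f(j')|\le|f(j)-\omega f(j')|+|\varrho(j)-\varrho(j')|\,|f(j')|. \tag{4.4}$$
The last term is non-zero only on edges inside $[-K,r]$ or $[L-r,L+K]$.

On $[-K,r]$ we have $f=\Psi_-+O_K(L^{-2})$, and similarly at the other end. By Proposition 4.1(2), for large $L$ these edges contribute at most $C$ to $Q_{x,I}(f)$, and $|f(j)|^2\le C(1+\delta(j))$ on them. The squares of the last terms in (4.4) thus sum to at most
$$C\sum_{i\le K}\frac{1+i}{(1+i)^2\log^2K}\le\frac C{\log K}.$$
Squaring (4.4) and using the Cauchy–Schwarz inequality, we get
$$Q_x(\varrho f)\le Q_{x,I}(f)+\frac{C}{\sqrt{\log K}} .$$
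Also $\|\varrho f\|^2=\|f\|^2-O_K(1)$. Together with (4.3), this gives the bound on $\overline E$. ∎

## 5. The local limit theorem

**Theorem 5.1.** Let $G=N\rtimes_\alpha\mathbb Z$ with $\alpha$ hyperbolic. Let $\mu$ be a symmetric probability measure whose support is finite and generates $G$. For every $g\in G$, as $n\to\infty$,
$$\mu^{*n}(g)\ \sim\ \mathsf d\,c_+c_-\sqrt{\frac{2\pi}{3h}}\,\Bigl(\frac{\pi^2\sigma^2n}{h}\Bigr)^{1/6}\exp\Bigl(-\frac32(\pi\sigma h)^{2/3}n^{1/3}\Bigr).$$
If $\mathsf d=2$, then $n$ is restricted to the parity of the words representing $g$.

*Proof.* Put
$$M=\Bigl(\frac{\pi^2\sigma^2n}h\Bigr)^{1/3},\qquad F(t)=ht+\frac{hM^3}{2t^2}.$$
The convex function $F$ has its minimum $\frac32hM$ at $t=M$, and $F''(M)=3h/M$.

Fix $K$. In the notation of Theorem 4.3, define
$$\mathcal S_K=\sum_{M/3\le L\le2M}e^{-hL}\iint_{D_+\times D_-}e^{-n\mathcal E}\,du\,dv .$$
With $\ell=\ell_-^K+\ell_+^K$, we have $e^{-hL-n\mathcal E}=e^{h\ell}e^{-F(L+\ell)}$. Laplace's method for the sum over $L$ is uniform for bounded $\ell$. It gives
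$$\mathcal S_K\sim\sqrt{\frac{2\pi M}{3h}}\;e^{-3hM/2}\iint_{D_+\times D_-}e^{h\ell}\,du\,dv. \tag{5.1}$$
We shall squeeze $Z_n$ between multiples of $\mathcal S_K$.

Call a well *long* if its length is at least $M/5$. Call it *selected* if its length lies in $[M/3,2M]$ and no other long well lies within distance $M$. By Lemma 3.2(2) and invariance of $dx$, for $M/3\le L\le2M$,
$$\operatorname{vol}\{x:\ [0,L]\text{ is a well but is not selected}\}\le CMe^{-hL-hM/5}. \tag{5.2}$$
A *block* is a selected well enlarged by $K$ sites on each side. For large $n$, the blocks are disjoint.

*First part: the upper bound.* Let $J$ be a maximal interval outside the blocks. Take for $\mathcal P$ all bad sites $b$ with $[b-R,b+R]\subset J$.

The interval $J$ has at least $M-2K-1$ sites, and the wells near a finite end of $J$ are not long. So $\mathcal P$ has a point within $R+M/5+3$ of each such end. For large $n$, it follows that $\gamma\le M/2$ on the end segments.

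Let $L(j)$ be the length of the well containing $j$, with $L(j)=0$ for bad $j$. Between consecutive points of $\mathcal P$ we have $\gamma(j)=L(j)+2$. Proposition 3.3 shows that $H_{x,J}$ dominates multiplication by
$$\mathcal V(j)=\frac9{10}\cdot\frac{\pi^2\sigma^2}{2\max(L(j)+2,\,M/2)^2}.$$

Dropping the edges that leave the blocks, we see that $H_x$ dominates the direct sum of the free truncations to the blocks and of $\mathcal V$ elsewhere. This direct sum is covariant. By Lemma 2.4(1) and invariance of $dx$,
$$Z_n\le\sum_L\int_{[0,L]\text{ selected}}\operatorname{tr}\phi_n\bigl(H_{x,[-K,L+K]}\bigr)\,dx+\int_{0\notin\text{blocks}}e^{-n\mathcal V(0)}\,dx. \tag{5.3}$$

For selected wells, $nL^{-7/2}\to0$ and $n\mathcal E\ge cM$. By Theorem 4.3, the trace is at most
$$e^{-nE_1}+(L+2K)e^{-2n\mathcal E}=(1+o(1))\,e^{-n\mathcal E}.$$
By Lemma 3.2(1), the first term of (5.3) is thus at most $(1+o(1))\mathcal S_K$.

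We split the second term into three cases.

- If $L(0)+2\le M/2$, the integrand is $e^{-1.8hM}$.
- The set where $L(0)>2M$ has measure $O(Me^{-2hM})$.
- Otherwise $0$ lies in an unselected well of length $L\in[M/3,2M]$, with $L+2>M/2$. Then
$$hL+n\mathcal V(0)\ge0.9\,F(L+2)-2h\ge1.35\,hM-2h .$$
By (5.2), this case contributes $O(M^3e^{-1.55hM})$.

All three contributions are negligible compared with (5.1). Hence $Z_n\le(1+o(1))\mathcal S_K$.

*Second part: the lower bound.* In the definition of $Z_n$, keep only those $x$ for which $0$ lies in a block. Invariance of $dx$ and Lemma 2.4(2) give
$$Z_n\ge\sum_L\int_{[0,L]\text{ selected}}\phi_n(\overline E)\,dx .$$
Here $n\le CL^3$ and $n\overline E^{\,2}\to0$. Theorem 4.3 therefore yields
$$\phi_n(\overline E)\ge(1-o(1))\,e^{-C/\sqrt{\log K}}\,e^{-n\mathcal E}.$$
For each $L$, the function $e^{-n\mathcal E}$ varies by a bounded factor over $D_+\times D_-$. By (5.2), the unselected pairs $(u,v)$ have measure $o(1)$. Consequently,
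$$(1-o(1))\,e^{-C/\sqrt{\log K}}\,\mathcal S_K\ \le\ Z_n\ \le\ (1+o(1))\,\mathcal S_K .$$

Let $n\to\infty$ and then $K\to\infty$. The integral in (5.1) tends to $c_+c_-$ by bounded convergence. With Lemma 2.4(3), this proves the theorem for $g=e$ and even $n$.

*Third part: other elements.* This is the ratio limit argument of Avez [4]. For $f=\mu^{*n}$, we have $\|f-\delta_g*f\|^2=2\bigl(p_{2n}-\mu^{*2n}(g)\bigr)$. Hence
$$\sum_g\mu^{*2}(g)\,\|f-\delta_g*f\|^2=2(p_{2n}-p_{2n+2})=o(p_{2n}).$$
By the triangle inequality, $\mu^{*2n}(g)\sim p_{2n}$ for every $g$ represented by a word of even length. If $\mathsf d=1$, this covers all of $G$. Odd times follow from $\mu^{*(2n+1)}(g)=\sum_s\mu(s)\,\mu^{*2n}(gs^{-1})$. ∎

**Example 5.2.** The defining relator of $BS(1,2)$ has odd length, so $\mathsf d=1$. The number of words of length $n$ in $a^{\pm1},t^{\pm1}$ that represent the identity is therefore equivalent to
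$$C\,4^n\,n^{1/6}\exp\Bigl(-\tfrac32\bigl(\tfrac12\pi^2\log^22\bigr)^{1/3}n^{1/3}\Bigr).$$
Writing $x(2^j)=e^{2\pi i\theta_j}$, the system which defines $\ell_\pm$, and hence $C$, is
$$\Psi(j+1)+\Psi(j-1)=(4-2\cos2\pi\theta_j)\,\Psi(j).$$

## 6. Higher rank

Now let $N=\mathbb Z^d$ and let $m$ be arbitrary. Write $\Pi:\mathbb R^d\to X=\mathbb R^d/\mathbb Z^d$ for the projection. Group the joint generalised eigenspaces of the commuting matrices $T^j$ by the moduli of the eigenvalues. This gives a decomposition $\mathbb R^d=\bigoplus_iV_i$ and linear forms $\chi_i$ on $\mathbb R^m$. With $d_i=\dim V_i$, they satisfy
$$|\det T^j|_{V_i}|=e^{d_i\chi_i(j)},\qquad\|T^j|_{V_i}\|\le C(1+|j|)^de^{\chi_i(j)},\qquad\sum_id_i\chi_i=0. \tag{6.1}$$
The group $G$ has exponential growth exactly when some $\chi_i$ is non-zero.

Give $\mathbb R^m$ the Euclidean structure in which $\nu$ has identity covariance. For a bounded open convex set $\Omega$, let $\lambda(\Omega)$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$, and put
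$$h(\Omega)=\sum_id_i\sup_\Omega\chi_i .$$
By (6.1), $h(\Omega)$ is invariant under translations of $\Omega$.

**Theorem 6.1.** Let $G=\mathbb Z^d\rtimes\mathbb Z^m$ have exponential growth. Let $\mu$ be a symmetric probability measure whose support is finite and generates $G$. Then, along even $n$,
$$-n^{-1/3}\log p_n\ \longrightarrow\ \kappa=\inf_\Omega\bigl(h(\Omega)+\lambda(\Omega)\bigr).$$

*Proof.* By Lemma 2.4(3), it suffices to treat $Z_n$. Put $L=n^{1/3}$ and fix $\delta\in(0,1/2)$.

*First part: the lower bound.* Take $\Omega\ni0$, and a smooth function $f_0$ with compact support in $\Omega$ and Rayleigh quotient less than $\lambda(\Omega)+\delta$. Put $f(j)=f_0(j/L)$.

Consider the points $x=\Pi(\tilde x)$ whose components satisfy
$$|\tilde x_i|\le n^{-d-2}\exp\bigl(-L\sup_\Omega\chi_i\bigr).$$
They have measure $n^{-O(1)}e^{-Lh(\Omega)}$. By (6.1), all their phases on $L\Omega$ are $1+O(1/n)$. For large $n$, therefore, $Q_x(f)\le(\lambda(\Omega)+2\delta)L^{-2}\|f\|^2$.

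Apply Lemma 2.4(2) to the support of $f$, which has polynomial size, and integrate over $x$. This gives
$$Z_n\ge n^{-O(1)}\exp\bigl(-L(h(\Omega)+\lambda(\Omega)+3\delta)\bigr).$$

*Second part: reduction to wells.* Let $\mathcal B=[-rn,rn]^m$, and let $E(x)$ be the lowest eigenvalue of the absorbing truncation to $\mathcal B$. On $[0,2]$ we have $\phi_n(E)\le(1-E/2)^{2n}$. Closed paths of $2n$ steps from $0$ stay in $\mathcal B$. Hence
$$Z_n\le\int e^{-nE(x)}\,dx .$$

Take $U=\Pi(W)$, where $W=\prod_iW_i$ is a product of balls so small that $\mathbb Z^d\cap(T^kW-W)=\{0\}$ for $|k|\le r$. A *well* $\mathcal C$ is now a component of the set of good sites of $\mathcal B$, two sites being adjacent if their distance is at most $r$.

Choose $j_0\in\mathcal C$, and let $\tilde x\in W$ lift $T^{j_0}x$. As in Lemma 3.2(1), $T^{j-j_0}\tilde x\in W$ for all $j\in\mathcal C$. Put $t_i=\max_{j\in\mathcal C}\chi_i(j-j_0)\ge0$.

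Take a union bound over $j_0$ and the maximising sites, and use the determinants in (6.1). For any $b_i\ge0$, we obtain
$$\operatorname{vol}\{x:\text{ some well has }t_i\ge b_iL\text{ for all }i\}\le n^{O(1)}\exp\Bigl(-L\sum_id_ib_i\Bigr). \tag{6.2}$$
The points $x$ having a well with some $t_i\ge\kappa L$ thus contribute at most $n^{O(1)}e^{-\kappa L}$. We discard them. To each remaining well we attach the vector $\mathbf b$ with $b_i=\delta\lfloor t_i/(\delta L)\rfloor$. It ranges over a finite set independent of $n$.

*Third part: the upper bound.* Let $Y$ be the orthogonal complement of $\bigcap_i\ker\chi_i$, and put
$$\Omega_{\mathbf b}=\{y\in Y:\ \chi_i(y)<b_i+2\delta\text{ for all }i\}.$$
This set is bounded, because $\sum_id_i\chi_i=0$. Let $\lambda_{\mathbf b}$ be its principal eigenvalue in $Y$. Taking its product with large balls of $Y^\perp$ shows that
$$\sum_id_ib_i+\lambda_{\mathbf b}\ge\kappa-2d\delta. \tag{6.3}$$

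The principal eigenfunction of $\Omega_{\mathbf b}$ is smooth and positive on the compact convex subset $\{\chi_i\le b_i+\delta\text{ for all }i\}$. For $j\in\mathcal C$, let $\beta(j)$ be its value at the projection of $(j-j_0)/L$ onto $Y$. Call $j$ *inner* if $j+k_s\in\mathcal C$ for all $s$. By Taylor's formula,
$$\frac{H_{0,\mathcal C}\beta(j)}{\beta(j)}=\begin{cases}L^{-2}\bigl(\lambda_{\mathbf b}+O_\delta(1/L)\bigr)&\text{if }j\text{ is inner},\\ O_\delta(1/L)&\text{otherwise}.\end{cases}$$

Let $f$ be supported in $\mathcal B$. Every site of $\mathcal B$ that is not inner lies within distance $r$ of a bad site or of a site outside $\mathcal B$, hence of a pin of $f$. As in (3.2),
$$Q_x(f)\ge(1-\delta)\sum_{\mathcal C}Q_{0,\mathcal C}(|f|)+c\delta\sum_{j\text{ not inner}}|f(j)|^2 .$$
For large $n$, Lemma 2.3 now gives $E(x)\ge(1-2\delta)L^{-2}\min_{\mathcal C}\lambda_{\mathbf b}$. If there is no well, then $E(x)\ge c\delta$.

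Combining this with (6.2) and (6.3), we get
$$Z_n\le n^{O(1)}\exp\bigl(-(1-2\delta)(\kappa-2d\delta)L\bigr).$$
Letting $\delta\to0$ in both bounds finishes the proof. ∎

**Remark 6.2.** For $m=1$, Theorem 6.1 gives $\kappa=\frac32(\pi\sigma h)^{2/3}$ without any hyperbolicity assumption. If the forms $\chi_i$ span the dual of $\mathbb R^m$, it suffices to minimise over polytopes $\{\chi_i<b_i\text{ for all }i\}$. For the unit group of a totally real cubic field acting on its ring of integers (modulo torsion in the unit group), these polytopes are triangles. For wreath products, by contrast, the optimal shape is a ball [8].

## 7. Conclusions

For hyperbolic extensions of abelian groups, every symmetric finitely supported walk obeys the same law $Cn^{1/6}\exp(-\kappa n^{1/3})$. The interior of a well, where the system is exponentially close to its limit, determines $\kappa$ and the power $1/6$. The two walls affect only the constant $C$. We have expressed $C$ as a limit over truncated systems, but have not evaluated it numerically.

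Several cases remain open. Our comparison of quadratic forms needs a symmetric measure. For non-hyperbolic matrices and in higher rank, we have found the constant in the exponent but not the polynomial factor. Finally, it is natural to ask whether $n^{-1/3}\log p_{2n}$ converges on every polycyclic group of exponential growth, including those with a non-abelian nilpotent radical.
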